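\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Failure of the Gibbs Property in the Driven Lattice Gas]{Interfaces and the Failure of the Gibbs Property in the Driven Lattice Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Katz--Lebowitz--Spohn driven lattice gas at infinite field, we prove that no Gibbs measure is stationary. The result holds in every dimension $d\ge2$, at every positive finite temperature, for attractive and repulsive coupling, and for all translation-invariant absolutely summable interactions. Integration by parts against a stationary Gibbs measure gives an identity that is valid at every configuration. Near a flat interface this identity closes on one particle and one vacancy, and it gives two incompatible values for their energy when they meet. At finite field in the plane, with Metropolis or heat-bath rates, we show at every such temperature that the pair potential of a stationary Gibbs measure could not be summable.
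\end{abstract}

\maketitle

\section{Introduction}

The driven lattice gas of Katz, Lebowitz and Spohn \cite{KLS84} is an Ising lattice gas with exchange dynamics, kept out of equilibrium by a uniform field. A configuration is an element $\eta$ of $\Omega=\{0,1\}^{\Z^d}$, and the formal Hamiltonian is
\[
 H_0(\eta)=-J\sum_{\{x,y\}:\,|x-y|=1}\eta_x\eta_y .
\]
The inverse temperature is absorbed into $J$. We write $\eta^x$ for $\eta$ with the value at $x$ flipped, and $\eta^b$ for $\eta$ with the values at the ends of the bond $b$ exchanged. In a field of strength $E$ along $e_1$, a particle at $x$ jumps to an empty neighbor $y$ at rate
\begin{equation}\label{eq:rates}
 \varphi\bigl(H_0(\eta^{\{x,y\}})-H_0(\eta)-E(y_1-x_1)\bigr),\qquad \varphi(h)=e^{-h/2}g(h),
\end{equation}
where $g$ is positive and even. The usual choices are the Metropolis rate $\varphi(h)=\min\{1,e^{-h}\}$ and the heat-bath rate $\varphi(h)=1/(1+e^h)$. At \emph{infinite field}, jumps by $e_1$ have rate one, jumps by $-e_1$ are forbidden, and transverse jumps keep the rates \eqref{eq:rates}. For both usual choices this is the limit $E\to\infty$. It is the version of the model used in most simulations \cite{SZ95}.

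When $E=0$ the Ising Gibbs measures are stationary, and when $J=0$ the Bernoulli measures are stationary. For $d\ge2$ and nonzero $E$ and $J$, the stationary measures are not known. It is an old question whether they are Gibbs measures for some effective interaction; see the discussions in \cite{EFS93,ELS96}. Expansions and simulations show power-law correlations at high temperature \cite{ZWLV88,GLMS90,LT05}, which suggests a negative answer. These calculations do not decide the question, since an absolutely summable interaction may have long range and involve arbitrarily many sites. The expansions also do not reach low temperatures.

We use a general form of the Gibbs property. An \emph{energy} is a real function $W(\eta,\zeta)$, defined when $\eta$ and $\zeta$ differ at finitely many sites, with three properties. It is additive, so that $W(\eta,\zeta)+W(\zeta,\omega)=W(\eta,\omega)$. It is invariant under translations. Finally, $\eta\mapsto W(\eta,\eta^x)$ is continuous in the product topology. A translation-invariant interaction $\Phi$ is \emph{absolutely summable} if $\sum_{A\ni0}\|\Phi_A\|_\infty<\infty$. It then defines the energy
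\[
 W(\eta,\zeta)=\sum_A\bigl[\Phi_A(\zeta)-\Phi_A(\eta)\bigr].
\]
A probability measure $\mu$ is \emph{canonical Gibbs} for $W$ if
\begin{equation}\label{eq:gibbs}
 \int f(\eta^b)\,d\mu=\int f(\eta)\,e^{-W(\eta,\eta^b)}\,d\mu
\end{equation}
for every bond $b$ and every bounded measurable $f$; compare \cite{Geo79}. Gibbs measures with any chemical potential, and their mixtures, have this property. We call $\mu$ \emph{trivial} if it is concentrated on the empty and the full configuration. Gibbs measures have full support, so they are not trivial.

\begin{theorem}[Infinite field]\label{thm:main}
Let $d\ge2$, $J\ne0$ and $E=\infty$. A stationary measure that is canonical Gibbs for some energy is trivial. In particular, no Gibbs measure of a translation-invariant absolutely summable interaction is stationary.
\end{theorem}

There is no restriction on the size or sign of $J$ or on the density, and the measure need not be translation invariant. The proof uses the configurations in Figure~\ref{fig:interface}. They are unstable under the dynamics, but the Gibbs property applies to them as it does to typical configurations.

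\begin{figure}[htbp]
\centering
\begin{tikzpicture}[x=.46cm,y=.46cm,font=\small]
 \foreach \s in {0,10,20}{
  \begin{scope}[shift={(\s,0)}]
   \foreach \i in {0,...,7}{
    \fill (\i,-1) circle (2.6pt);
    \foreach \j in {0,1,2}{\draw[gray] (\i,\j) circle (2.6pt);}}
  \end{scope}}
 \foreach \i in {0,...,7}{\fill (\i,0) circle (2.6pt);}
 \foreach \i in {0,1,4,6}{\fill (\i,1) circle (2.6pt);}
 \foreach \i in {10,11,13,14,15,16,17}{\fill (\i,0) circle (2.6pt);}
 \fill (16,1) circle (2.6pt);
 \foreach \i in {20,21,22,24,25,26,27}{\fill (\i,0) circle (2.6pt);}
 \fill (23,1) circle (2.6pt);
 \node at (3.5,3.2) {(a) One free layer};
 \node at (13.5,3.2) {(b) Separated pair};
 \node at (23.5,3.2) {(c) Aligned pair};
 \draw[->] (-1.3,-1)--(-1.3,2) node[midway,left] {$e_1$};
\end{tikzpicture}
\caption{Perturbations of a flat interface, with the field pointing upward. No jump along the field can lead into (a) or (b). Exactly one such jump leads into (c), and it starts from the flat interface.}
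\label{fig:interface}
\end{figure}

At finite field we prove a weaker statement, again at all temperatures. Identify a configuration with its set of particles. The \emph{pair potential} of an energy $W$ is
\[
 U(r)=W(\varnothing,\{0,r\})-2W(\varnothing,\{0\}),\qquad r\ne0 .
\]

\begin{theorem}[Finite field in the plane]\label{thm:finite}
Let $d=2$, $J\ne0$ and $0<E<\infty$, and assume $g(J+E)\ne g(J-E)$. If a nontrivial stationary measure is canonical Gibbs for $W$, then $\sum_r|U(r)|=\infty$. In particular, no Gibbs measure of a translation-invariant interaction with
\begin{equation}\label{eq:moment}
 \sum_{A\ni0}|A|\,\|\Phi_A\|_\infty<\infty
\end{equation}
is stationary.
\end{theorem}

For Metropolis and heat-bath rates, $g(h)$ is strictly decreasing in $|h|$, so the assumption on $g$ always holds. Condition \eqref{eq:moment} covers every absolutely summable interaction that couples a bounded number of sites. We do not exclude all absolutely summable interactions at finite field.

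In Section~\ref{sec:identity} we integrate the generator by parts and restrict the resulting identity to two layers of an interface (Proposition~\ref{prop:layer}). Section~\ref{sec:meeting} applies this identity to three families of measures. The first fixes the energy of a widely separated particle and vacancy. The second fixes their energy when they meet. The third links these two values through a maximum principle. Section~\ref{sec:finite} treats finite field. The consequences of the two theorems come first, in Section~\ref{sec:applications}.

\section{Discussion and applications}\label{sec:applications}

Theorem~\ref{thm:main} can be stated without reference to an interaction (Corollary~\ref{cor:conditional}). It also constrains the steady states of finite systems at the order of their volume (Corollary~\ref{cor:torus}). The Ising Hamiltonian enters its proof through a single number, so the result extends to other lattice gases (Corollary~\ref{cor:pair}).

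\subsection{Conditional probabilities}

\begin{corollary}[Failure of quasilocality or positivity]\label{cor:conditional}
Let $d\ge2$, $J\ne0$ and $E=\infty$, and let $\mu$ be a translation-invariant stationary measure. Then $\mu(\eta_0=1\mid\eta_x,\ x\ne0)$ has no continuous version with values in $(0,1)$.
\end{corollary}

\begin{proof}
Suppose that such a version exists. By compactness it is bounded away from $0$ and $1$, so $\mu$ has full support. The image of $\mu$ under the flip at $x$ has a positive continuous density $\rho_x$ with respect to $\mu$. Flips are commuting involutions, so
\[
 \rho_x(\eta)\rho_x(\eta^x)=1,\qquad
 \rho_x(\eta)\rho_y(\eta^x)=\rho_y(\eta)\rho_x(\eta^y).
\]
These identities hold almost surely, and hence everywhere. Thus $W(\eta,\eta^x)=-\log\rho_x(\eta)$ extends to an energy for which \eqref{eq:gibbs} holds. This contradicts Theorem~\ref{thm:main}.
\end{proof}

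\subsection{Steady states on a torus}
Let $\Phi$ be translation invariant and absolutely summable, and put $f_\Phi=\sum_{A\ni0}|A|^{-1}\Phi_A$. Identify configurations on $(\Z/n\Z)^d$ with periodic configurations. Let $\gamma_n$ be the law on the torus with weights $Z_n^{-1}\exp(-\sum_xf_\Phi(\tau_x\eta))$, where $\tau_x$ denotes translation. The interaction may include any chemical potential.

\begin{corollary}[No effective Hamiltonian at volume order]\label{cor:torus}
Assume the hypotheses of Theorem~\ref{thm:main}, or those of Theorem~\ref{thm:finite} together with \eqref{eq:moment}. For any stationary laws $\mu_n$ of the dynamics on $(\Z/n\Z)^d$, the relative entropies satisfy
\[
 \liminf_{n\to\infty}n^{-d}\operatorname{Ent}(\mu_n\mid\gamma_n)>0 .
\]
\end{corollary}

\begin{proof}
Averaging $\mu_n$ over translations preserves stationarity and does not increase the relative entropy, so we may assume that $\mu_n$ is translation invariant. Pass to a subsequence along which the lower limit is attained and $\mu_n\to\mu$ weakly. The rates are local, so $\mu$ is stationary. With $S$ denoting Shannon entropy,
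\[
 n^{-d}\operatorname{Ent}(\mu_n\mid\gamma_n)=n^{-d}\log Z_n-n^{-d}S(\mu_n)+\mu_n(f_\Phi).
\]
The first term tends to the pressure $p(\Phi)$ and the last to $\mu(f_\Phi)$. Subadditivity of entropy over boxes of fixed size gives $\limsup n^{-d}S(\mu_n)\le s(\mu)$, where $s$ is the specific entropy. The lower limit is therefore at least $p(\Phi)-s(\mu)+\mu(f_\Phi)$. By the variational principle \cite[Theorem~15.39]{Geo11}, this quantity is nonnegative, and it vanishes only if $\mu$ is Gibbs for $\Phi$. Our theorems exclude that case.
\end{proof}

\subsection{Other Hamiltonians}
Replace $H_0$ by $-\frac12\sum_{x\ne y}K(x-y)\eta_x\eta_y$, where $K$ is even and finitely supported and $K(0)=0$. Keep the rule \eqref{eq:rates} for transverse jumps, and take $E=\infty$.

\begin{corollary}[Pair interactions]\label{cor:pair}
Let $d\ge2$. The conclusion of Theorem~\ref{thm:main} holds whenever
\begin{equation}\label{eq:pair}
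 K(e_1)+\sum_{z:\,z_1=0}K(z)\ne0 .
\end{equation}
\end{corollary}

\begin{proof}
Fill the half-space $\{x_1\le0\}$ and move the particle at $0$ to $e_1$. Its interaction energy is $-\sum_{z_1\le0}K(z)$ before the move and $K(e_1)-\sum_{z_1\le-1}K(z)$ after it. The difference is the left side of \eqref{eq:pair}. Now apply Proposition~\ref{prop:general}.
\end{proof}

\subsection{Connections to earlier results and open problems}

\subsubsection*{Gibbs measures and irreversible dynamics}
Lebowitz and Schonmann suggested that stationary measures of irreversible systems should typically fail to be Gibbs \cite{LS88}. Rigorous examples include the two-species exclusion process \cite{Spe94} and cellular automata with one-sided noise \cite{FT03}. K\"unsch studied the consequences of assuming that an irreversible spin system has a stationary Gibbs measure \cite{Kun84}. The corresponding question for driven exchange dynamics is discussed in \cite{ELS96}. Lemma~\ref{lem:identity} is an identity of the type used in that literature, and the convexity step in Lemma~\ref{lem:far} is a version of Holley's free energy argument \cite{Hol71}. To our knowledge, the use of the interface and of the particle--vacancy pair is new.

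One-way jumps alone do not prevent the Gibbs property, as the case $J=0$ shows. The restriction $d\ge2$ is also necessary. In one dimension the infinite-field model is the totally asymmetric simple exclusion process, which preserves Bernoulli measures.

\subsubsection*{Long-range effective interactions}
Slowly decaying correlations and effective interactions, and their dependence on the choice of rates, are known from the calculations in \cite{ZWLV88,GLMS90,LT05}. Theorem~\ref{thm:finite} rests on the same quadrupole mechanism. The additional point is a planar argument showing that the quadrupole moment has no zeros in the stated range of $J$ and $E$.

\subsubsection*{Remaining cases}
At finite field a backward jump can lead into the flat interface, so the equations of Section~\ref{sec:meeting} no longer close. Whether Theorem~\ref{thm:main} holds for $E<\infty$ remains open. Theorem~\ref{thm:finite} does not cover $d\ge3$ or the rate $\varphi(h)=e^{-h/2}$. We also do not know whether the stationary conditional probabilities are continuous on a set of full measure.

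\section{The stationarity identity and its restriction to an interface}\label{sec:identity}

\subsection{Integration by parts}
Write the generator as
\[
 Lf(\eta)=\sum_bc_b(\eta)\bigl[f(\eta^b)-f(\eta)\bigr],
\]
with $c_b(\eta)=0$ when $\eta^b=\eta$. The rates are local and translation covariant. A stationary measure satisfies $\int Lf\,d\mu=0$ for every local $f$ \cite[Chapter~I]{Lig85}.

From now on, $\mu$ is a nontrivial stationary measure that is canonical Gibbs for an energy $W$. Put $M=\sup_\eta|W(\eta,\eta^0)|<\infty$ and
\begin{equation}\label{eq:D}
 D_b(\eta)=c_b(\eta^b)\,e^{-W(\eta,\eta^b)}-c_b(\eta).
\end{equation}
Each $D_b$ is continuous, and it vanishes when the two ends of $b$ have the same value.

\begin{lemma}[Stationarity at every configuration]\label{lem:identity}
For $\Lambda_n=\{1,\ldots,n\}^d$,
\[
 \lim_{n\to\infty}n^{-d}\sup_{\eta\in\Omega}\Bigl|\sum_{b\cap\Lambda_n\ne\varnothing}D_b(\eta)\Bigr|=0 .
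\]
\end{lemma}

\begin{proof}
We first show that $\mu$ has full support. By additivity, \eqref{eq:gibbs} extends to every permutation of finitely many sites. If $\eta$ has exactly $N$ particles, with $1\le N<\infty$, each of its infinitely many translates has mass at least $e^{-2MN}\mu(\{\eta\})$. Hence $\mu(\{\eta\})=0$. The same argument applies to vacancies. Since $\mu$ is nontrivial, it gives positive mass to the configurations with infinitely many particles and infinitely many vacancies. Each of these is carried into any given cylinder set by some finite permutation. There are countably many such permutations and they preserve null sets, so every cylinder has positive mass.

Fix $\eta$, and let $A$ be the set of configurations that agree with $\eta$ on $\Lambda_n$. Stationarity and \eqref{eq:gibbs} give
\[
 0=\int L\ind_A\,d\mu=\int_A\sum_{b\cap\Lambda_n\ne\varnothing}D_b\,d\mu .
\]
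Since $\mu(A)>0$,
\[
 \Bigl|\sum_{b\cap\Lambda_n\ne\varnothing}D_b(\eta)\Bigr|
 \le\sum_{b\cap\Lambda_n\ne\varnothing}\sup_{\zeta\in A}|D_b(\zeta)-D_b(\eta)|.
\]
The terms on the right are uniformly bounded. By uniform continuity they tend to zero as the distance from $b$ to $\Lambda_n^c$ grows, uniformly in $\eta$. The sum is therefore $o(n^d)$.
\end{proof}

\subsection{Two free layers}
For the rest of this section and in Section~\ref{sec:meeting}, we take $d\ge2$ and $E=\infty$. Thus
\[
 c_{\{x,x+e_1\}}(\eta)=\eta_x(1-\eta_{x+e_1}).
\]
We allow $H_0$ to be any translation-invariant Hamiltonian of finite range, with energy $W_0$. Besides locality and translation covariance, we use only two properties of the rates on a transverse bond $b$:
\begin{equation}\label{eq:balance}
 c_b(\eta)>0\ \text{ if }\eta^b\ne\eta,\qquad
 c_b(\eta^b)=c_b(\eta)\,e^{W_0(\eta,\eta^b)} .
\end{equation}
Both follow from \eqref{eq:rates}. With $G=W-W_0$, they give
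\begin{equation}\label{eq:transverse}
 D_b(\eta)=c_b(\eta)\bigl(e^{-G(\eta,\eta^b)}-1\bigr)\qquad\text{for transverse }b .
\end{equation}

Layer $j$ is the set $\{x:x_1=j\}$. Let $\cS$ consist of the configurations in which all layers $j\le-1$ are full and all layers $j\ge2$ are empty. The \emph{flat interface} $\xi\in\cS$ is given by $\xi_x=\ind_{\{x_1\le0\}}$. Set
\[
 b_0=\{0,e_1\},\qquad
 A_0=\{\eta:\eta_0=0,\ \eta_{e_1}=1\},\qquad
 B=\bigl\{\{x,x+e_i\}:x\in\{0,e_1\},\ 2\le i\le d\bigr\}.
\]
A measure on $\cS$ is \emph{homogeneous} if it is invariant under translations orthogonal to $e_1$.

\begin{proposition}[The interface identity]\label{prop:layer}
For every homogeneous probability measure $\nu$ on $\cS$,
\begin{equation}\label{eq:layer}
 \sum_{b\in B}\int D_b\,d\nu+\int_{A_0}\bigl(e^{-W(\eta,\eta^{b_0})}-1\bigr)\,d\nu=0 .
\end{equation}
\end{proposition}

\begin{proof}
For $\eta\in\cS$ and $m\ge3$, let $\eta^{(m)}$ be the configuration of period $2m$ in direction $e_1$ that agrees with $\eta$ on layers $-m+1,\ldots,m$. Apply Lemma~\ref{lem:identity} to $\eta^{(m)}$ and integrate with respect to $\nu$. By homogeneity and periodicity, the means of $D_b(\eta^{(m)})$ sum to zero over the bonds $\{je_1,je_1+e_i\}$ with $-m<j\le m$ and $1\le i\le d$.

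Among these bonds, only the following can join different values. They are the bonds in $B$, the three bonds $\{je_1,(j+1)e_1\}$ with $j=-1,0,1$, and the bond $\{me_1,(m+1)e_1\}$. As $m\to\infty$, the configuration seen from the last bond converges to $1-\xi$, uniformly in $\eta$. Its contribution therefore tends to $s=D_{b_0}(1-\xi)$, which does not depend on $\nu$. In the other terms, continuity allows us to replace $\eta^{(m)}$ by $\eta$.

A bond along the field contributes $-1$ if its values, read in the direction $e_1$, are $10$. It contributes $e^{-W(\eta,\eta^b)}$ if they are $01$. The four values at $-e_1,0,e_1,2e_1$ are $1,\eta_0,\eta_{e_1},0$. On $A_0$ they contain the pattern $10$ twice and the pattern $01$ once, at $b_0$. Off $A_0$ they contain $10$ once and do not contain $01$. Hence the left side of \eqref{eq:layer} equals $1-s$ for every $\nu$. For $\nu=\delta_\xi$ the left side is zero, so $s=1$.
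\end{proof}

We will apply \eqref{eq:layer} to Gibbs measures on layers. Let $F$ be layer $1$, or the union of layers $0$ and $1$, and let $\cS_F$ consist of the configurations that agree with $\xi$ off $F$. Suppose $W'$ is additive and continuous as in the definition of an energy, and invariant under translations orthogonal to $e_1$. Then there is a homogeneous probability measure $\nu$ on $\cS_F$ such that
\begin{equation}\label{eq:flip}
 \int f(\eta^x)\,d\nu=\int f(\eta)\,e^{-W'(\eta,\eta^x)}\,d\nu,\qquad x\in F .
\end{equation}
Indeed, give weight $e^{-W'(\xi,\eta)}$ to each $\eta$ that agrees with $\xi$ outside a finite subset of $F$, normalize, and let this subset increase to $F$. By continuity, every weak limit satisfies \eqref{eq:flip}. So does every weak limit of averages of its translates over large transverse boxes, and such a limit is homogeneous. By \eqref{eq:flip}, $\nu$ has full support in $\cS_F$ and satisfies \eqref{eq:gibbs}, with $W'$ in place of $W$, for bonds inside $F$.

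\section{The meeting of a particle and a vacancy}\label{sec:meeting}

For $r\in\Z^{d-1}$, let $\zeta_r$ be obtained from $\xi$ by moving the particle at $0$ to $(1,r)$. Panel (b) of Figure~\ref{fig:interface} shows $\zeta_r$ with $r\ne0$, and panel (c) shows $\zeta_0=\xi^{b_0}$. We first compare $W$ with $W_0$ for large $r$.

\begin{lemma}[The separated pair]\label{lem:far}
We have $G(\xi,\zeta_r)\to0$ as $|r|\to\infty$.
\end{lemma}

\begin{proof}
\textbf{Step 1. Exchanges in one layer.}
Let $F$ be layer $1$, and let $\nu$ satisfy \eqref{eq:flip} with $W'=W_0$. Layer $0$ is full, so $\nu(A_0)=0$. For a bond $b\subset F$, the change of variables $\eta\mapsto\eta^b$ and \eqref{eq:balance} give
\[
 \int c_b(\eta)G(\eta,\eta^b)\,d\nu=\int c_b(\eta)G(\eta^b,\eta)\,d\nu .
\]
Since $G$ is antisymmetric, both sides vanish. By \eqref{eq:transverse} and \eqref{eq:layer},
\[
 \sum_{b\in B,\ b\subset F}\int c_b(\eta)\bigl(e^{-G(\eta,\eta^b)}-1+G(\eta,\eta^b)\bigr)\,d\nu=0 .
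\]
The integrands are nonnegative and continuous, and $\nu$ has full support in $\cS_F$. Thus $G(\eta,\eta^b)=0$ for every $\eta\in\cS_F$ and every $b\in B$ contained in $F$. By translation, this holds for all bonds in $F$. The layer is connected, so $G$ vanishes for every finite rearrangement of it. In particular, if $x,y\in F$ are both empty in $\eta\in\cS_F$, then
\begin{equation}\label{eq:samecost}
 G(\eta,\eta^x)=G(\eta,\eta^y).
\end{equation}

\noindent\textbf{Step 2. The first and last particles of a layer.}
Let $\lambda=G(\xi,\xi^{e_1})$. This is the value of $G$ for adding the first particle to layer $1$. Let $\eta(R)$ be obtained from $\xi$ by filling all sites of $F$ within distance $R$ of $e_1$, except $e_1$ itself. Apply \eqref{eq:samecost} to $\eta(R)$ with $x=e_1$, and send $y$ to infinity in $F$. This is possible because $d\ge2$. Seen from $y$, the configuration converges to the flat interface, so
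\[
 G\bigl(\eta(R),\eta(R)^{e_1}\bigr)=\lambda .
\]
Now let $R\to\infty$ and translate by $-e_1$. We obtain $G(\xi^0,\xi)=\lambda$. Finally, additivity and continuity give
\[
 G(\xi,\zeta_r)=G(\xi,\xi^0)+G(\xi^0,\zeta_r)\longrightarrow-\lambda+\lambda=0. \qedhere
\]
\end{proof}

The next lemma concerns $W$ itself. Here we integrate \eqref{eq:layer} against a measure for which the transverse terms vanish, so that only the meeting term remains.

\begin{lemma}[The aligned pair]\label{lem:aligned}
We have $W(\xi,\zeta_0)=0$.
\end{lemma}

\begin{proof}
Let $F$ be the union of layers $0$ and $1$. Call a site a \emph{defect} of $\eta$ if $\eta$ differs from $\xi$ there. For $\theta>0$, let $W'$ be $W$ plus $\theta$ times the change in the number of defects, and let $\nu_\theta$ satisfy \eqref{eq:flip}. A transverse exchange does not change the number of defects. Hence $\nu_\theta$ satisfies \eqref{eq:gibbs} with the energy $W$ for each $b\in B$, and \eqref{eq:D} gives $\int D_b\,d\nu_\theta=0$. Since $\nu_\theta(A_0)>0$, identity \eqref{eq:layer} becomes
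\begin{equation}\label{eq:meanone}
 \int e^{-W(\eta,\eta^{b_0})}\,\nu_\theta(d\eta\mid A_0)=1 .
\end{equation}
For $x\in F\setminus b_0$, the flip at $x$ preserves $A_0$, so \eqref{eq:flip} gives
\[
 \nu_\theta(x\text{ is a defect}\mid A_0)\le e^{M-\theta}.
\]
Thus $\nu_\theta(\,\cdot\mid A_0)$ converges weakly to the point mass at $\zeta_0$ as $\theta\to\infty$. The integrand in \eqref{eq:meanone} is continuous, and therefore $e^{-W(\zeta_0,\xi)}=1$.
\end{proof}

\begin{proposition}[A necessary condition]\label{prop:general}
Let $d\ge2$ and $E=\infty$, and let the transverse rates satisfy \eqref{eq:balance} for a translation-invariant Hamiltonian $H_0$ of finite range. If some nontrivial stationary measure is canonical Gibbs for an energy, then $W_0(\xi,\zeta_0)=0$.
\end{proposition}

\begin{proof}
Fix $r$. For large $n$, form the configuration in $\cS$ with vacancies at $(0,nz)$ and extra particles at $(1,r+nz)$, for $z\in\Z^{d-1}$. Apply \eqref{eq:layer} to the uniform measure on its $n^{d-1}$ transverse translates, and multiply by $n^{d-1}$. The transverse terms that remain come from the $4(d-1)$ bonds touching one vacancy and one extra particle. The meeting term is present only if $r=0$. Letting $n\to\infty$ and using \eqref{eq:transverse} gives
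\begin{equation}\label{eq:closed}
 \sum_{b\ \mathrm{transverse}}c_b(\zeta_r)\bigl(e^{-G(\zeta_r,\zeta_r^b)}-1\bigr)
 +\ind_{\{r=0\}}\bigl(e^{-W(\zeta_0,\xi)}-1\bigr)=0 .
\end{equation}
The last term is zero by Lemma~\ref{lem:aligned}.

Set $u(r)=e^{-G(\xi,\zeta_r)}$. A transverse jump of either defect turns $\zeta_r$ into a transverse translate of $\zeta_{r'}$, where $r'$ is a neighbor of $r$. In that case $e^{-G(\zeta_r,\zeta_r^b)}=u(r')/u(r)$, and every neighbor $r'$ occurs. Thus \eqref{eq:closed} reads
\[
 \sum_{r':\,|r'-r|=1}q(r,r')\bigl(u(r')-u(r)\bigr)=0,\qquad r\in\Z^{d-1},
\]
with all $q(r,r')>0$. By Lemma~\ref{lem:far}, $u(r)\to1$ at infinity. The maximum principle gives $u\equiv1$. In particular $G(\xi,\zeta_0)=0$, and Lemma~\ref{lem:aligned} yields $W_0(\xi,\zeta_0)=W(\xi,\zeta_0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In $\xi$, the particle at $0$ has $2d-1$ occupied neighbors. After moving to $e_1$ it has none. For the Ising Hamiltonian we therefore have $W_0(\xi,\zeta_0)=(2d-1)J\ne0$, and Proposition~\ref{prop:general} applies.
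\end{proof}

\section{Two particles at finite field}\label{sec:finite}

Now let $d=2$ and $0<E<\infty$, with the Ising Hamiltonian. Lemma~\ref{lem:identity} still applies. The relative position of two particles is a walk on $V=\Z^2\setminus\{0\}$. A step of this walk in direction $\pm e_i$ that changes $H_0$ by $h$ can be made by either particle. Its total rate is $\psi_i(h)$, where
\[
 \psi_1(h)=\varphi(h-E)+\varphi(h+E),\qquad \psi_2(h)=2\varphi(h).
\]
Let $N=\{\pm e_1,\pm e_2\}$. No two sites of $N$ are adjacent. In direction $\pm e_i$, the walk leaves $N$ at rate $\alpha_i=\psi_i(J)$, enters $N$ at rate $\beta_i=\psi_i(-J)$, and makes all other steps at rate $s_i=\psi_i(0)$. Substituting $\varphi(h)=e^{-h/2}g(h)$ gives
\begin{equation}\label{eq:tau}
 \alpha_2e^J=\beta_2,\qquad
 \tau:=\alpha_1e^J-\beta_1=2e^{J/2}\sinh(E/2)\bigl(g(J-E)-g(J+E)\bigr).
\end{equation}
The hypothesis of Theorem~\ref{thm:finite} is that $\tau\ne0$.

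Give an edge of $V$ in direction $e_i$ the conductance $C=\beta_i$ if it touches $N$, and $C=s_i$ otherwise. Define
\[
 \Delta f(r)=\sum_{r'\sim r}C(r,r')\bigl(f(r')-f(r)\bigr),\qquad
 \cE(f,k)=\sum_{\{r,r'\}}C(r,r')\bigl(f(r')-f(r)\bigr)\bigl(k(r')-k(r)\bigr).
\]

\begin{lemma}[A harmonic test function]\label{lem:test}
There is a function $h$ on $V$, even in each coordinate, such that $\Delta h=0$, $h(r)=O(|r|^2)$, and the increments of $h$ across edges at $r$ are $O(|r|)$. Moreover, the numbers
\[
 a=h(2e_1)-h(e_1),\qquad a'=h(e_1+e_2)-h(e_2)
\]
are nonnegative and are not both zero.
\end{lemma}

\begin{proof}
\textbf{Step 1. Construction.}
The function $h_0(r)=r_1^2/s_1-r_2^2/s_2$ is harmonic for the unmodified network on $\Z^2$, which has conductance $s_i$ in direction $e_i$. Hence $\Delta h_0$ has finite support. Its sum is the flux of $h_0$ out of a large box, which is zero. The map $f\mapsto\sum f\Delta h_0$ is therefore a bounded functional on the Hilbert space of functions with $\cE(f,f)<\infty$, taken modulo constants. Let $k$ represent this functional. Then $\Delta k=-\Delta h_0$. Averaging over coordinate reflections makes $k$ even in each coordinate.

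Put $h=h_0+k$. Since $\cE(k,k)<\infty$, the increments of $k$ tend to zero at infinity, and the growth bounds follow. Harmonicity at $e_1$ and $e_2$ gives
\begin{equation}\label{eq:axes}
 \beta_1a=2\beta_2\bigl(h(e_1)-h(e_1+e_2)\bigr),\qquad
 2\beta_1a'=\beta_2\bigl(h(e_2)-h(2e_2)\bigr).
\end{equation}

\noindent\textbf{Step 2. The signs.}
Consider the planar graph $Q=V\cap[0,R]^2$. Its outer arc runs from $(R,0)$ through $(R,R)$ to $(0,R)$. At each step of this arc, $h_0$ decreases by at least $\min\{1/s_1,1/s_2\}$. For large $R$, the function $h$ is therefore strictly decreasing along the arc.

Suppose $a<0$. By \eqref{eq:axes}, $h(2e_1)<h(e_1)<h(e_1+e_2)$. A site with a strictly lower neighbor also has a strictly higher one, and conversely. By reflection symmetry these neighbors can be chosen in the closed quadrant. We thus obtain a path in $Q$ from $e_1$ to a point $p_+$ of the arc along which $h$ strictly increases. We also obtain a path from $2e_1$ to a point $p_-$ of the arc along which $h$ strictly decreases. The first path has $h\ge h(e_1)$ and the second has $h<h(e_1)$, so they are disjoint.

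Since $h(p_+)>h(p_-)$, the points $e_1,2e_1,p_+,p_-$ occur in this cyclic order on the outer face of $Q$. The two paths must then intersect, which is a contradiction. Hence $a\ge0$. Interchanging the axes and replacing $h$ by $-h$ gives $h(2e_2)\le h(e_2)$. By \eqref{eq:axes}, $a'\ge0$.

\noindent\textbf{Step 3. Nondegeneracy.}
Suppose $a=a'=0$. By \eqref{eq:axes} and symmetry, $h$ takes a single value on $N$ and on all neighbors of $N$ in $V$. Assign this value to the origin. The increments of $h$ now vanish on all modified edges, so $h$ is harmonic for the unmodified network on $\Z^2$. So is $h-h_0$. Its increments in each direction are harmonic and square summable, and hence zero. This gives $a=h_0(2e_1)-h_0(e_1)=3/s_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Apply Lemma~\ref{lem:identity} to a periodic repetition of the configuration $\{0,r\}$, and let the period tend to infinity. Only the bonds touching the particles contribute, so continuity gives $\sum_bD_b(\{0,r\})=0$. By \eqref{eq:D}, this says that $w(r)=e^{-U(r)}$ is an invariant measure for the relative walk.

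Set $u=e^{-J}w$ on $N$ and $u=w$ elsewhere. By \eqref{eq:tau}, the net flow of $w$ from $r$ to a neighbor $r'$ is $C(r,r')(u(r)-u(r'))$, with one exception. When $r\in N$ and $r'=r\pm e_1$, there is an additional flow $\tau u(r)$ from $r$ to $r'$. The total flow is divergence free. Thus, for finitely supported $f$,
\begin{equation}\label{eq:weak}
 \cE(u,f)=\tau\sum_{r\in N}u(r)\sum_{r'\in V:\,r'=r\pm e_1}\bigl(f(r')-f(r)\bigr).
\end{equation}

Suppose that $\sum_r|U(r)|<\infty$, so that $u-1$ is summable. Let $\chi$ be smooth and compactly supported on $\mathbb R^2$, with $\chi=1$ near the origin, and take $f(r)=\chi(r/R)h(r)$. By Lemma~\ref{lem:test}, $\Delta f$ is bounded uniformly in $R$ and vanishes for $|r|\le cR$, with $c>0$ fixed. Therefore
\[
 \cE(u,f)=-\sum_r\bigl(u(r)-1\bigr)\Delta f(r)\longrightarrow0\qquad\text{as }R\to\infty .
\]
For large $R$, the right side of \eqref{eq:weak} equals
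\[
 \tau\Bigl[\bigl(u(e_1)+u(-e_1)\bigr)a+2\bigl(u(e_2)+u(-e_2)\bigr)a'\Bigr].
\]
This is nonzero, because $\tau\ne0$, $u>0$, and $a,a'$ are nonnegative and not both zero. The contradiction proves that $\sum_r|U(r)|=\infty$.

Finally, if $W$ comes from an interaction $\Phi$, then
\[
 U(r)=\sum_{A\ni0,r}\bigl[\Phi_A(\{0,r\})-\Phi_A(\{0\})-\Phi_A(\{r\})+\Phi_A(\varnothing)\bigr].
\]
Hence $\sum_r|U(r)|\le4\sum_{A\ni0}|A|\,\|\Phi_A\|_\infty$, and \eqref{eq:moment} cannot hold.
\end{proof}

\end{document}
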